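# A two-sided branching theorem, strong arc decompositions, and weighted dijoins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $3k$-arc-strong digraph contains $k$ out-branchings and $k$ in-branchings, all pairwise arc-disjoint, with arbitrarily prescribed roots. This settles three conjectures.

- Thomassen's conjecture on arc-disjoint in- and out-branchings holds with the optimal constant $3$.
- The conjecture of Bang-Jensen and Yeo holds: every $6$-arc-strong digraph has two arc-disjoint strong spanning subdigraphs. More generally, every $3k$-arc-strong digraph has $k$ of them.
- The conjecture of Shepherd and Vetta holds: every weighted digraph with minimum dicut weight $\tau$ packs $\lfloor \tau/3\rfloor$ dijoins.

For general weights, it was not known that any value of $\tau$ guarantees even two dijoins. For unit weights, our result improves the best general bound towards Woodall's conjecture from $\lfloor\tau/6\rfloor$ to $\lfloor\tau/3\rfloor$.

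## 1. Introduction

Digraphs are finite and loopless, and parallel arcs are allowed. We write $d^-_D(X)$ and $d^+_D(X)$ for the numbers of arcs of $D=(V,A)$ entering and leaving $X\subseteq V$. The digraph is *$k$-arc-strong* if $d^-_D(X)\ge k$ whenever $\emptyset\ne X\ne V$, and *strong* if it is $1$-arc-strong. An *out-branching* is a spanning tree directed away from its root. An *in-branching* is a spanning tree directed towards its root.

If $\emptyset\neq X\ne V$ and no arc enters $X$, the set of arcs leaving $X$ is a *dicut*. A *dijoin* is an arc set meeting every dicut. Given $w:A\to\mathbb Z_{\ge0}$, we say that $(D,w)$ *packs $k$ dijoins* if there are dijoins $J_1,\dots,J_k$ such that each arc $a$ lies in at most $w(a)$ of them.

### 1.1 The problems and previous results

Let $\tau$ be the minimum weight of a dicut. Woodall [16] conjectured that $\tau$ dijoins can be packed when all weights are $1$. Edmonds and Giles [10] conjectured the same for arbitrary weights, and Schrijver [13] disproved this. Shepherd and Vetta [14] proposed that the weighted statement is true up to a constant factor.

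**Conjecture A (Shepherd and Vetta).** Every weighted digraph packs $\Omega(\tau)$ dijoins.

They found a half-integral packing of value $\tau/2$. Cornuéjols, Liu and Ravi [7] used nowhere-zero flows to pack $\lfloor\tau/6\rfloor$ dijoins in the unweighted case, with better ratios when the underlying graph is highly edge-connected. Their method extends to weights whose support is bridgeless. They left the general weighted case open, including whether a large $\tau$ guarantees two dijoins. Exact weighted results are known for chordal digraphs [8], and for $\tau=2$ when the support is connected [1].

The obstacle identified in [7] is a pair of older conjectures; see [4] for a survey. Edmonds' theorem [9] gives $k$ arc-disjoint out-branchings in a $k$-arc-strong digraph, and it also gives $k$ arc-disjoint in-branchings. It gives no control over how the two families intersect.

**Conjecture B (Thomassen [15]).** There is a constant $K$ such that every $K$-arc-strong digraph has an out-branching and an in-branching, with prescribed roots, that are arc-disjoint.

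**Conjecture C (Bang-Jensen and Yeo [6]).** There is a constant $K$ such that every $K$-arc-strong digraph has two arc-disjoint strong spanning subdigraphs.

Previous results concern special classes. These include semicomplete digraphs [5, 6], semicomplete compositions [3], digraphs of independence number two [2], and, very recently, dense digraphs [17]. To my knowledge, no constant was known to suffice for general digraphs in either conjecture. The value $K=2$ fails in Conjecture B even when the roots may be chosen freely [2].

### 1.2 New results

Our main theorem is a two-sided version of Edmonds' theorem.

**Theorem 1.** *Let $D=(V,A)$ be a digraph and let $R_1,\dots,R_p,B_1,\dots,B_q$ be subsets of $V$. Put*
$$r(X)=|\{i: R_i\cap X=\emptyset\}|,\qquad b(X)=|\{j: B_j\cap X=\emptyset\}|.$$
*Suppose that every nonempty $X\subseteq V$ satisfies*
$$d^-_D(X)\ge 2r(X)+b(X)\qquad\text{and}\qquad d^+_D(X)\ge r(X)+2b(X).$$
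*Then there are pairwise disjoint arc sets $F_1,\dots,F_p,F'_1,\dots,F'_q$ such that, for all $i$ and $j$, every vertex can be reached from $R_i$ in $(V,F_i)$ and can reach $B_j$ in $(V,F'_j)$.*

It implies all three conjectures.

**Theorem 2.** *Let $p\ge q\ge 0$. Every $(2p+q)$-arc-strong digraph contains $p$ out-branchings and $q$ in-branchings, all pairwise arc-disjoint, with arbitrarily prescribed roots. In particular, Conjecture B holds with $K=3$, which is best possible.*

**Theorem 3.** *Every $3k$-arc-strong digraph contains $k$ pairwise arc-disjoint strong spanning subdigraphs. In particular, Conjecture C holds with $K=6$.*

**Theorem 4.** *If every dicut of $(D,w)$ has weight at least $\tau$, then $(D,w)$ packs $\lfloor\tau/3\rfloor$ dijoins. In particular, Conjecture A holds.*

We also prove the final conjecture of [7], on orientations of mixed graphs (Corollary 7). The proofs of Theorems 1–4 use no external result beyond the submodularity of cut functions.

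### 1.3 Method and credits

As in Lovász's proof of Edmonds' theorem [11], we grow the branchings from their roots while maintaining cut inequalities for the unused arcs. The new idea is to let these inequalities fail by one unit, but only on sets containing one special vertex.

Adding a suitable trail to a branching moves this defect to the other end of the trail. We keep moving it until it reaches a vertex that already belongs to all branchings of one direction. There it can be repaired by extending a branching of the other direction, at the cost of just one new defect. Defects therefore never accumulate.

The trails come from Lemma 5, which controls in-degrees and out-degrees simultaneously. That lemma is in the spirit of Mader's theorem [12] that any two vertices of a $k$-arc-strong digraph are joined by a path whose arc-deletion leaves a $(k-1)$-arc-strong digraph. The passage from branchings to strong subdigraphs to dijoins is due to Shepherd and Vetta [14], and is also used in [7].

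## 2. Preliminaries

We write $[\mathcal S]$ for $1$ if the statement $\mathcal S$ is true, and $0$ otherwise. From now on, the functions $\alpha,\beta,\gamma$ and the credits defined below are evaluated only on **nonempty** sets.

A *trail* is a directed walk with no repeated arc; it may consist of a single vertex. For a trail $P$ in a digraph $G$, we write $V(P)$ for its vertex set and $G-P$ for the digraph obtained by deleting its arcs.

A *credit* on a finite set $U$ is an integer-valued function $c$ on the nonempty subsets of $U$ such that

- $c(X)\le c(Y)$ whenever $X\subseteq Y$, and
- $c(X)+c(Y)\ge c(X\cap Y)+c(X\cup Y)$ whenever $X\cap Y\ne\emptyset$.

Credits may take negative values. Constants are credits, and so is $X\mapsto[X\cap T\ne\emptyset]$ for each fixed set $T$. Sums of credits are credits. In particular, $X\mapsto[x\in X]$ and $X\mapsto-[X\cap T=\emptyset]$ are credits.

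Let $G$ be a digraph, let $U\subseteq V(G)$, and let $c,c'$ be credits on $U$. For a spanning subdigraph $H$ of $G$ and $X\subseteq U$, define
$$\alpha_H(X)=d^-_H(X)+c(X),\qquad \beta_H(X)=d^+_H(X)+c'(X).$$
The degrees count all arcs of $H$, including those with an end outside $U$. We use two uncrossing inequalities.

**(U1)** If $X\cap Y\neq\emptyset$, then $\alpha_H(X)+\alpha_H(Y)\ge\alpha_H(X\cap Y)+\alpha_H(X\cup Y)$. The same holds for $\beta_H$.

**(U2)** If $X\setminus Y$ and $Y\setminus X$ are nonempty, then $\alpha_H(X)+\beta_H(Y)\ge\alpha_H(X\setminus Y)+\beta_H(Y\setminus X)$.

Inequality (U1) follows from the submodularity of $d_H^-$ and $d_H^+$. For (U2), apply the submodularity of $d^-_H$ to $X$ and $V(G)\setminus Y$. This gives
$$d^-_H(X)+d^+_H(Y)\ge d^-_H(X\setminus Y)+d^+_H(Y\setminus X).$$
Now add $c(X)\ge c(X\setminus Y)$ and $c'(Y)\ge c'(Y\setminus X)$.

## 3. The trail lemma

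Keep the notation of Section 2 and let $W\subseteq U$. A *$(W,U)$-trail* is a trail that starts in $W$ and all of whose arcs have their tails in $U$. Thus only its last vertex may lie outside $U$. A $(W,U)$-trail $P$ in $G$ with first vertex $x$ is

- *in-safe* if $\alpha_{G-P}(X)\ge0$ for all $X\subseteq U$;
- *out-safe* if $\beta_{G-P}(X)\ge-[x\in X]$ for all $X\subseteq U$;
- *safe* if it is both.

Each of these properties passes to initial segments of $P$.

**Lemma 5.** *Suppose that*
$$\alpha_G(X)\ge[X\cap W=\emptyset]\quad\text{and}\quad\beta_G(X)\ge[X\cap W=\emptyset]\qquad\text{for all }X\subseteq U.\tag{1}$$
*If some $(W,U)$-trail ends at a vertex $t$, then some safe $(W,U)$-trail ends at $t$.*

**Proof.** We use strong induction on $|U|$, over all digraphs, credits and sets $W$. By (1), the one-vertex trails in $W$ are safe. Moving along the given trail one arc at a time, it therefore suffices to prove the following.

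> $(*)$ If a safe trail ends at $u\in U$ and $e=uv$ is an arc of $G$, then some safe trail ends at $v$.

We first describe a rerouting operation, and then use it twice.

**Rerouting inside a set.** Let $S$ be a safe trail from $x$ to $s\in U$, and let $Z\subseteq U$ be a nonempty set with $s\notin Z$. Put
$$H=G-S,\qquad W_Z=Z\cap(W\cup V(S)).$$
For each spanning subdigraph $L$ of $G$, put
$$\gamma_L(X)=\beta_L(X)+[x\in X].$$
The function $\gamma$ has the same form as $\beta$, with a different credit, so (U1) and (U2) apply to it.

Since $S$ is safe, $\alpha_H$ and $\gamma_H$ are nonnegative on all subsets of $U$. If $X\subseteq Z$ misses $W_Z$, then $X$ misses $W$ and no arc of $S$ has an end in $X$. Hence $\alpha_H(X)\ge1$ and $\gamma_H(X)\ge1$ by (1). Thus (1) holds with $H,Z,W_Z,\alpha,\gamma$ in place of $G,U,W,\alpha,\beta$. Moreover, $|Z|<|U|$.

Suppose that some $(W_Z,Z)$-trail in $H$ ends at $v$. By induction, there is such a trail $Q$, with first vertex $y\in W_Z$, satisfying
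$$\alpha_{H-Q}(X)\ge0\quad\text{and}\quad\gamma_{H-Q}(X)\ge-[y\in X]\qquad\text{for all }X\subseteq Z.\tag{2}$$

Define a trail $S*Q$ as follows. If $y\in V(S)$, follow $S$ to its first visit to $y$, and then follow $Q$. Otherwise $y\in W$, and we put $S*Q=Q$. In both cases $S*Q$ is a $(W,U)$-trail ending at $v$, and $G-(S*Q)$ contains $H-Q$.

**Claim.** *The trail $S*Q$ is out-safe, provided that every $X\subseteq U$ with $X\not\subseteq Z$ satisfies*
$$\gamma_{H-Q}(X)\ge0,\tag{3}$$
$$\beta_{H-Q}(X)\ge-[y\in X]\quad\text{if }V(S)\subseteq X.\tag{4}$$
*Both conditions hold for any $X$ that no arc of $Q$ leaves.*

*Proof of the claim.* First suppose $y\in V(S)$. Then $S*Q$ starts at $x$, so we need $\gamma_{G-(S*Q)}(X)\ge0$. This follows from (2) and (3) unless $y\in X\subseteq Z$. In that case $\gamma_{H-Q}(X)\ge-1$. The discarded part of $S$ runs from $y\in X$ to $s\notin X$, so it restores an arc leaving $X$, as required.

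Now suppose $y\notin V(S)$. We need $\beta_{G-Q}(X)\ge-[y\in X]$. If $V(S)\subseteq X$, then $X\not\subseteq Z$ because $s\in X$, and (4) applies. Otherwise at least $[x\in X]$ arcs of $S$ leave $X$. Then (2) and (3) give
$$\beta_{G-Q}(X)\ge\gamma_{H-Q}(X)\ge-[y\in X].$$

Finally, suppose that no arc of $Q$ leaves $X$. Then $\gamma_{H-Q}(X)=\gamma_H(X)\ge0$. If also $V(S)\subseteq X$, then $\beta_{H-Q}(X)=\beta_G(X)\ge0$. This proves the claim.

We now prove $(*)$. Let $P$ be a safe trail from $x$ to $u\in U$. If $v\in V(P)$, an initial segment of $P$ suffices. So assume $v\notin V(P)$; in particular, $e$ is not an arc of $P$.

**Step 1.** *There is an out-safe trail $P'$ ending at $v$ such that*
$$\alpha_{G-P'}(X)\ge-[v\in X]\qquad\text{for all }X\subseteq U.\tag{5}$$

The trail consisting of $P$ followed by $e$ satisfies (5). We are done if it is out-safe. Otherwise there is a set $Z\subseteq U$ with
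$$u\in Z,\qquad v\notin Z,\qquad \beta_{G-P}(Z)+[x\in Z]=0.\tag{6}$$
Choose $Z$ inclusion-maximal subject to (6).

If $V(P)\subseteq Z$, the last expression in (6) would equal $\beta_G(Z)+1\ge1$. So $P$ visits a vertex outside $Z$. Let $S$ be the initial segment of $P$ ending at the last such visit, and use the rerouting notation for $S$ and $Z$. No arc of $P$ after $S$ leaves $Z$, so
$$\gamma_H(Z)=0.$$
In particular, $W_Z\ne\emptyset$.

Let $Z_0$ be the set of vertices reachable from $W_Z$ in the induced subdigraph $H[Z]$. Every arc of $H$ leaving $Z_0$ also leaves $Z$. If $u\notin Z_0$, then $e$ leaves $Z$ but not $Z_0$. Monotonicity of credits would then give $\gamma_H(Z_0)\le\gamma_H(Z)-1<0$, which is impossible. Hence $u\in Z_0$, and some $(W_Z,Z)$-trail in $H$ ends at $v$.

Take $Q$ and $y$ as in (2). The last arc of $Q$ goes from $Z$ to $v$, and all its other arcs lie inside $Z$. Therefore
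$$\gamma_{H-Q}(Z)=-1.\tag{7}$$
We show that $P'=S*Q$ has the required properties.

*Inequality (5).* It suffices to show that $\alpha_{H-Q}(X)\ge-[v\in X]$. If $X\subseteq Z$, use (2). If $X\supseteq Z$, no arc of $Q$ enters $X$, so $\alpha_{H-Q}(X)=\alpha_H(X)\ge0$. In the remaining case, (U2), (2) and (7) give
$$
\begin{aligned}
\alpha_{H-Q}(X)&\ge\alpha_{H-Q}(X\setminus Z)+\gamma_{H-Q}(Z\setminus X)-\gamma_{H-Q}(Z)\\
&\ge\alpha_{H-Q}(X\setminus Z)\\
&=\alpha_H(X\setminus Z)-[v\in X]\ \ge\ -[v\in X].
\end{aligned}
$$

*Out-safety.* We check (3) and (4) for $X\not\subseteq Z$. If $X\cap Z=\emptyset$, no arc of $Q$ leaves $X$, and both hold. So suppose that $X$ meets $Z$. We have
$$\gamma_{H-Q}(X\cup Z)=\gamma_H(X\cup Z)-[v\notin X].$$
If $v\notin X$, the maximality of $Z$ gives $\gamma_H(X\cup Z)\ge\gamma_{G-P}(X\cup Z)\ge1$. So $\gamma_{H-Q}(X\cup Z)\ge0$ whether or not $v\in X$. By (U1), (2) and (7),
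$$\gamma_{H-Q}(X)\ge\gamma_{H-Q}(X\cap Z)+\gamma_{H-Q}(X\cup Z)-\gamma_{H-Q}(Z)\ge1-[y\in X].$$
This implies both (3) and (4). By the claim, $P'$ is out-safe. Step 1 is complete.

**Step 2.** *There is a safe trail ending at $v$.*

Let $P'$ be given by Step 1. We now define $x,S,Z,Q$ afresh, starting with $x$ as the first vertex of $P'$.

Assume that $P'$ is not in-safe, since otherwise we are done. Let $S$ be its longest in-safe initial segment. Then $S$ is safe. Let $s$ be the last vertex of $S$, and let $f$ be the next arc of $P'$. By the choice of $S$, the arc $f$ enters a set $Z\subseteq U$ with $\alpha_{G-S}(Z)=0$. Thus $s\in U\setminus Z$. Also $\alpha_{G-P'}(Z)<0$, so (5) gives $v\in Z$.

Use the rerouting notation for this $S$ and $Z$. Let $Z_0$ be the set of vertices that can reach $v$ in $H[Z]$. Every arc of $H$ entering $Z_0$ also enters $Z$. By monotonicity of credits, $\alpha_H(Z_0)\le\alpha_H(Z)=0$. Hence $Z_0$ meets $W_Z$, and some $(W_Z,Z)$-trail in $H$ ends at $v$.

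Take $Q$ and $y$ as in (2). This time $Q$ lies entirely inside $Z$, so
$$\alpha_{H-Q}(Z)=0.\tag{8}$$
We show that $S*Q$ is safe.

*In-safety.* If $X\cap Z=\emptyset$ or $X\supseteq Z$, then $\alpha_{H-Q}(X)=\alpha_H(X)\ge0$. Hence, for any $X$ meeting $Z$, (U1), (2) and (8) give
$$\alpha_{H-Q}(X)\ge\alpha_{H-Q}(X\cap Z)+\alpha_{H-Q}(X\cup Z)-\alpha_{H-Q}(Z)\ge0.$$

*Out-safety.* We check (3) and (4) for $X\not\subseteq Z$. If $X\supseteq Z$, no arc of $Q$ leaves $X$, and both hold. Otherwise (U2), (2) and (8) give
$$\beta_{H-Q}(X)\ge\beta_{H-Q}(X\setminus Z)+\alpha_{H-Q}(Z\setminus X)-\alpha_{H-Q}(Z)\ge\beta_H(X\setminus Z).$$
Since $S$ is out-safe, $\beta_H(X\setminus Z)\ge-[x\in X]$. This proves (3).

If $V(S)\subseteq X$, then $f$ leaves $X\setminus Z$. The arc $f$ belongs to $H$ but not to $G-P'$. Since $P'$ is out-safe,
$$\beta_H(X\setminus Z)\ge\beta_{G-P'}(X\setminus Z)+1\ge0.$$
This proves (4). By the claim, $S*Q$ is out-safe.

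This proves $(*)$ and the lemma. ∎

## 4. Proof of Theorem 1

Denote the given sets by $R_i^0$ and $B_j^0$. A *configuration* consists of vertex sets $R_i\supseteq R_i^0$ and $B_j\supseteq B_j^0$, together with pairwise disjoint arc sets $F_1,\dots,F_p,F'_1,\dots,F'_q$, such that

- every vertex of $R_i$ can be reached from $R_i^0$ in $(V,F_i)$, and
- every vertex of $B_j$ can reach $B_j^0$ in $(V,F'_j)$.

Its *size* is $\sum_i|R_i|+\sum_j|B_j|$. We must find a configuration in which all the sets $R_i$ and $B_j$ equal $V$.

Given a configuration, let $G$ be the spanning subdigraph of unused arcs. Define $r$ and $b$ using the current sets $R_i$ and $B_j$, and put
$$\alpha(X)=d^-_G(X)-2r(X)-b(X),\qquad\beta(X)=d^+_G(X)-r(X)-2b(X).$$
Since $-r$ and $-b$ are credits, both functions satisfy (U1).

Call the configuration *good* if there is a vertex $t$ for which at least one of the following holds:
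$$\alpha(X)\ge0\ \text{ and }\ \beta(X)\ge-[t\in X]\qquad\text{for all }X;\tag{9}$$
$$\beta(X)\ge0\ \text{ and }\ \alpha(X)\ge-[t\in X]\qquad\text{for all }X.\tag{10}$$

Reversing all arcs and exchanging the two families of sets exchanges $\alpha$ with $\beta$, and (9) with (10). We call this operation *mirroring*.

The next lemma serves both to move a defect and to repair one.

**Lemma 6.** *Suppose that a configuration, an index $i$ and a vertex $t\notin R_i$ satisfy*
$$\alpha(X)\ge-[t\in X\text{ and }X\cap R_i=\emptyset]\quad\text{and}\quad\beta(X)\ge-[t\in X]\qquad\text{for all }X.\tag{11}$$
*Then there is a good configuration of larger size.*

**Proof.** Put $m(X)=[X\cap R_i=\emptyset]$. Then $r(X)-m(X)$ counts the indices $h\ne i$ with $R_h\cap X=\emptyset$. Hence
$$c=-2(r-m)-b\qquad\text{and}\qquad c'=-(r-m)-2b$$
are credits on $V$.

Form $G^*$ from $G$ by adding a new vertex $t^*$ and one arc $tt^*$. By (11), every nonempty $X\subseteq V$ satisfies
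$$d^-_{G^*}(X)+c(X)=\alpha(X)+2m(X)\ge m(X),$$
$$d^+_{G^*}(X)+c'(X)=\beta(X)+[t\in X]+m(X)\ge m(X).$$
Thus hypothesis (1) of Lemma 5 holds for $G^*$, with $U=V$ and $W=R_i$.

Let $Z$ be the set of vertices that can reach $t$ in $G$. Then $d^-_G(Z)=0$. If $Z$ missed $R_i$, we would have $\alpha(Z)\le-2$, contrary to (11). Hence some $(R_i,V)$-trail in $G^*$ ends at $t^*$.

By Lemma 5 there is a safe such trail. Removing its last arc $tt^*$ leaves a trail $P$ in $G$, from some $x\in R_i$ to $t$, such that
$$d^-_{G-P}(X)+c(X)\ge0\quad\text{and}\quad d^+_{G-P}(X)+c'(X)\ge-[x\in X]\tag{12}$$
for all nonempty $X\subseteq V$.

Add the arcs of $P$ to $F_i$ and its vertices to $R_i$. This gives a configuration, and its size is larger because $t$ has joined $R_i$. Let $\alpha'$ and $\beta'$ be its two functions.

If $X$ meets $V(P)$, the new value of $r(X)$ is $r(X)-m(X)$. So $\alpha'(X)$ and $\beta'(X)$ are exactly the two left-hand sides in (12).

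If $X$ misses $V(P)$, then $\alpha'(X)=\alpha(X)$ and $\beta'(X)=\beta(X)$. Both are nonnegative by (11), since $t\notin X$.

The new configuration therefore satisfies (9), with $x$ in place of $t$. ∎

**Proof of Theorem 1.** By hypothesis, the configuration with the given vertex sets and empty arc sets is good. Choose a good configuration of maximum size. By mirroring, we may assume that it satisfies (9) for some vertex $t$.

If $t\notin R_i$ for some $i$, Lemma 6 gives a larger good configuration. Hence
$$t\in R_i\qquad\text{for every }i.\tag{13}$$

We claim that $\beta\ge0$ everywhere. Suppose not, and call $X$ *deficient* if $\beta(X)=-1$. By (9), every deficient set contains $t$, and $\beta\ge-1$ everywhere. So (U1) shows that the union of two deficient sets is deficient. Let $X^*$ be the union of all deficient sets.

By (13), $r(X^*)=0$. Therefore
$$-1=\beta(X^*)=d^+_G(X^*)-2b(X^*),$$
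which forces $b(X^*)\ge1$. Choose $j$ with $B_j\cap X^*=\emptyset$. Then $t\notin B_j$, and every deficient set misses $B_j$. Consequently
$$\beta(X)\ge-[t\in X\text{ and }X\cap B_j=\emptyset]\quad\text{and}\quad\alpha(X)\ge0\qquad\text{for all }X.$$
The mirror image of Lemma 6 now gives a larger good configuration. This contradiction proves the claim.

We now have $\alpha\ge0$ and $\beta\ge0$ everywhere. If any vertex were missing from some $R_i$ or $B_j$, Lemma 6 or its mirror image would apply to that vertex, again contradicting maximality. So all these sets equal $V$. ∎

## 5. Consequences

**Proof of Theorem 2.** Let each $R_i$ and each $B_j$ consist of the corresponding prescribed root. For $\emptyset\ne X\ne V$, both $2r(X)+b(X)$ and $r(X)+2b(X)$ are at most $2p+q$. For $X=V$, both are zero. So Theorem 1 applies. Each $F_i$ contains an out-branching, and each $F'_j$ an in-branching, with the prescribed root. The optimality of $K=3$ follows from [2], or from Proposition 8 below. ∎

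**Proof of Theorem 3.** Apply Theorem 2 with $p=q=k$ and a common root. The union of the $i$-th out-branching and the $i$-th in-branching is a strong spanning subdigraph. These $k$ unions are pairwise arc-disjoint. ∎

Grouping these subdigraphs and distributing the unused arcs arbitrarily gives a little more. The arcs of a $3(k_1+\dots+k_\ell)$-arc-strong digraph can be partitioned into $\ell$ spanning subdigraphs, the $i$-th of which is $k_i$-arc-strong.

**Proof of Theorem 4.** Put $k=\lfloor\tau/3\rfloor$. Build a digraph $H$ on $V$ as follows. For each arc $a=uv$ of $D$, take $3k$ *forward copies* from $u$ to $v$, and $w(a)$ *reverse copies* from $v$ to $u$.

Let $\emptyset\ne X\ne V$. If an arc of $D$ enters $X$, its forward copies give $d^-_H(X)\ge3k$. Otherwise the arcs of $D$ leaving $X$ form a dicut, and their reverse copies give $d^-_H(X)\ge\tau\ge3k$. So $H$ is $3k$-arc-strong.

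Take arc-disjoint strong spanning subdigraphs $H_1,\dots,H_k$ of $H$, by Theorem 3. Let $J_i$ consist of the arcs of $D$ that have a reverse copy in $H_i$. Each arc $a$ lies in at most $w(a)$ of the sets $J_i$.

Suppose that $X$ defines a dicut of $D$. Some arc of $H_i$ enters $X$, and it must be a reverse copy of an arc of that dicut. Hence each $J_i$ is a dijoin. ∎

For the last application, consider a mixed graph with vertex set $V$, undirected edges $E$ and arcs $A$. A *pseudo dicut* is an edge cut $\delta_E(X)$ such that $\emptyset\ne X\ne V$ and no arc of $A$ enters $X$. The final conjecture of [7] asks for a constant such that, if all pseudo dicuts have at least that size, then $E$ can be oriented with an edge in each direction across every pseudo dicut. The case $k=1$ below proves it.

**Corollary 7.** *If every pseudo dicut has at least $12k$ edges, then $E$ has an orientation with at least $k$ edges in each direction across every pseudo dicut.*

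We use the submodular flow theorem of Edmonds and Giles [10]. Two sets $X,Y\subseteq V$ *cross* if $X\cap Y\ne\emptyset$ and $X\cup Y\ne V$. Let $\mathcal C$ be a family closed under unions and intersections of crossing pairs, and let $g:\mathcal C\to\mathbb Z$ be submodular on such pairs. For a digraph on $V$, write $\delta^-(X)$ and $\delta^+(X)$ for the sets of arcs entering and leaving $X$. The theorem implies that the system
$$0\le z\le1,\qquad z(\delta^-(X))-z(\delta^+(X))\le g(X)\quad(X\in\mathcal C)$$
has an integral solution whenever it has a real one.

**Proof.** Let $\mathcal C$ consist of the nonempty proper subsets of $V$ that no arc of $A$ enters. Choose any orientation $E_0$ of $E$, and put $g(X)=d^-_{E_0}(X)-6k$. By hypothesis, $z\equiv1/2$ solves the system above for $(V,E_0)$. Take an integral solution and reverse the edges with $z=1$. In the resulting orientation $E_1$, at least $6k$ edges enter each $X\in\mathcal C$.

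Add $6k$ copies of every arc of $A$ to $(V,E_1)$. This digraph is $6k$-arc-strong, so it has $2k$ arc-disjoint strong spanning subdigraphs by Theorem 3. For every $X\in\mathcal C$, each of them contains an edge of $E_1$ entering $X$. Reversing the edges of $E_1$ used by the first $k$ subdigraphs gives the required orientation. ∎

## 6. Sharpness and remaining questions

For $p=q=1$ and a common root, Theorem 1 requires in-degree and out-degree at least $3$ for every nonempty set avoiding the root. The following example and its reverse show that neither bound can be lowered to $2$, however large the other is.

**Proposition 8.** *For every $k\ge2$ there is a digraph with a vertex $\rho$ such that*

- *$d^-(X)\ge k$ and $d^+(X)\ge2$ for every nonempty $X$ avoiding $\rho$, and*
- *every out-branching rooted at $\rho$ shares an arc with every in-branching rooted at $\rho$.*

*In particular, this digraph is $2$-arc-strong.*

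**Proof.** Take vertices $\rho$, $t$, $v_j$ and $x_{ij}$, for $1\le i,j\le k$. Include

- the $k$ paths $P_j=\rho\,x_{1j}\,x_{2j}\cdots x_{kj}\,t$;
- the arcs $x_{ij}v_j$;
- $k$ parallel copies of each of the arcs $tx_{ij}$, $t\rho$ and $v_j\rho$.

Let $X$ be nonempty and avoid $\rho$. If $t\in X$, every $P_j$ enters $X$. If $t\notin X$ and some $x_{ij}\in X$, the copies of $tx_{ij}$ enter $X$. Otherwise $X$ consists only of vertices $v_j$, each of which receives $k$ arcs from outside $X$. So $d^-(X)\ge k$.

If $X$ contains $t$ or some $v_j$, it sends at least $k$ arcs to $\rho$. Otherwise it contains some $x_{ij}$, and both $x_{ij}v_j$ and an arc of $P_j$ leave it. So $d^+(X)\ge2$.

The only paths from $\rho$ to $t$ are the $P_j$. Hence an out-branching rooted at $\rho$ contains some $P_j$. To reach $v_j$, it also contains an arc $x_{ij}v_j$. It then contains both arcs leaving $x_{ij}$, and every in-branching rooted at $\rho$ needs one of them. ∎

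Woodall's conjecture itself remains open, and I do not claim that the factor $3$ is optimal in Theorems 3 and 4. The proof is constructive, but the recursion in Lemma 5 does not evidently run in polynomial time. The packing of $\lfloor\tau/6\rfloor$ dijoins in [7] can be found in polynomial time, and it remains to be seen whether the packings here can be too.
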